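\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Soliton resolution for the sine-Gordon equation in the quarter plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for the sine-Gordon equation in the quarter plane, for arbitrary initial and boundary data of finite energy. Nothing is assumed about the Neumann value or about the zeros of the spectral functions. We prove that every solution converges, uniformly on the half-line, to a superposition of multi-solitons determined by the zeros of one bounded analytic function, and we compute its topological charge. Solitons of speed zero can occur, but not if the Dirichlet datum is within $c_*/t$ of its limit with $c_*<4$. The constant $4$ is optimal. We also find the limiting distribution of the energy and show that, in the sense of convergence in measure, the radiation is a sinusoidal wave of size $t^{-1/2}$. Its phase is given explicitly if the data carry an arbitrarily small weight.
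\end{abstract}

\maketitle

\section{Introduction}

The sine-Gordon equation
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u=0
\end{equation}
has a Lax pair, and on the line its long-time behavior can be read off from a Riemann--Hilbert (RH) problem. Using the method of Deift and Zhou \cite{DZ}, Cheng, Venakides, and Zhou \cite{CVZ} found the asymptotics of solitonless Schwartz class solutions. Chen, Liu, and Lu \cite{CLL} proved soliton resolution for generic data in weighted Sobolev spaces.

This paper concerns the {\it Dirichlet problem} in the quarter plane $\{x\ge0,\ t\ge0\}$,
\begin{equation}\label{data}
u(x,0)=u_0(x),\qquad u_t(x,0)=u_1(x),\qquad u(0,t)=g_0(t),
\end{equation}
where $u_0$ and $g_0$ tend to $2\pi N_x$ and $2\pi N_t$ for some integers $N_x,N_t$. The Neumann value $g_1(t)=u_x(0,t)$ is determined by these data and cannot be prescribed.

An RH approach to this problem was introduced by Fokas and Its \cite{FI} and developed by Fokas \cite{F}. The closest earlier work is that of Huang and Lenells \cite{HL}. They obtained the solitons, the radiation, and the topological charge, with error estimates, assuming that
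\begin{enumerate}
\item[$(i)$] $u_0-2\pi N_x$, $u_1$, $g_0-2\pi N_t$, {\it and the unknown function $g_1$} are of Schwartz class and satisfy the global relation;
\item[$(ii)$] two spectral functions $a$ and $d$ have finitely many zeros, all simple and off the jump contour, and distinct solitons have distinct speeds.
\end{enumerate}
The spectral function $d$ depends on $g_1$, so neither condition is an explicit condition on the data. Condition $(i)$ is also restrictive. For the linearized equation with $g_0=0$, it forces infinitely many moments of the initial data to vanish.

The need to control the Neumann value has been stressed by Antonopoulou and Kamvissis \cite{AK1,AK2}. With Chatziafratis, they recently obtained unconditional asymptotics for the defocusing nonlinear Schr\"odinger (NLS) equation on the half-line, with zero initial data and Dirichlet data decaying faster than $t^{-15/2}$ \cite{ACK1}. They also treated the Robin problem for the focusing NLS equation under a spectral condition \cite{ACK2}.

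Our purpose is to remove $(i)$ and $(ii)$ altogether. We assume only that the data \eqref{data} have finite energy. The function $d$ may then have infinitely many zeros, multiple zeros, zeros on the contour, and a singular inner factor. The results are as follows.
\begin{itemize}
\item Theorem \ref{thA} {\it constructs} the spectral function $d$ from \eqref{data} and shows that the global relation always holds.
\item Theorem \ref{thB} gives {\it soliton resolution}, uniformly for $x\geq 0$, and the topological charge.
\item Theorem \ref{thC} gives the {\it sharp decay threshold} $4/t$ for $g_0-2\pi N_t$, below which there are no solitons of speed zero.
\item Theorem \ref{thD} describes the {\it energy and the radiation}.
\end{itemize}
We do not recover the error estimates of \cite{HL} in this generality. The soliton expansion holds with a uniform error $o(1)$, and the radiation term is identified in the sense of convergence in measure.

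The proofs do not use contour deformations. The eigenfunctions of the Lax pair are bounded analytic functions of the spectral parameter, and we identify all their limits as $t\to\infty$. The idea of studying such limits comes from Remling's theorem \cite{R} and its KdV version \cite{K}. Hardy space factorization is also a standard tool for the $SU(2)$ nonlinear Fourier transform; see \cite{AMT}. The bound for $g_1$ in $L^2$ uses conservation laws, as was done for NLS in \cite{AK1}.

The main obstacle is the singular inner factor of $d$. For NLS, an atom of this factor corresponds to a rogue wave of infinite order \cite{BLM,RW}, and we must show that no such wave refocuses at a sequence of large times. We do this with a difference version of the Wronskian argument familiar from the Mason--Stothers theorem.

\subsection{Organization of the paper}
Section \ref{specsec} introduces the eigenfunctions and the multi-solitons, and Section \ref{mainsec} states the theorems. Theorems \ref{thA} and \ref{thC} are proved in Section \ref{Asec}, Theorem \ref{thB} in Sections \ref{limsec}--\ref{solsec}, and Theorem \ref{thD} in Sections \ref{ensec}--\ref{radsec}.

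\subsection{Notation}
\begin{enumerate}
\item[$-$] $\C_+$ is the upper half-plane, $D_1=\C_+\cap\{|k|>1\}$, and $D_2=\C_+\cap\{|k|<1\}$. A function is {\it symmetric} if $f(-\bar k)=\overline{f(k)}$.
\item[$-$] $e_1,e_2$ is the standard basis of $\C^2$, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|$ is the operator norm. The $\sigma_j$ are the Pauli matrices, $R_u=e^{-iu\sigma_2/2}$, and $\sigma_u=R_u\sigma_3R_u^{-1}=\sigma_3\cos u+\sigma_1\sin u$.
\item[$-$] $\theta=\theta_1x+\theta_2t$, where $\theta_1=\frac14(k-k^{-1})$ and $\theta_2=\frac14(k+k^{-1})$. We put $k_0(\zeta)=\sqrt{(1-\zeta)/(1+\zeta)}$ for $0\le\zeta\le1$, and $k_0(\zeta)=0$ for $\zeta>1$.
\item[$-$] Let $f\not\equiv0$ be bounded and analytic in an upper half-disk centered at $\kappa\in\R$. Then $\ord_\kappa f$ is the largest $\sigma\ge0$ such that $f(k)e^{i\sigma/(k-\kappa)}$ is bounded near $\kappa$. We put $\ord_\kappa0=\infty$. The order of a vector is the least order of its entries.
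\end{enumerate}
By the canonical factorization \cite[Ch.~II]{G}, the order measures the atom of the singular inner factor at $\kappa$. It is additive on products of scalar functions, and it vanishes if $f$ is analytic at $\kappa$. If $\sigma=\ord_\kappa f$ and $|f|\le C$ in the half-disk of radius $R$, then the maximum principle gives
\begin{equation}\label{ordbound}
|f(k)|\le Ce^{\sigma/R}\exp\big(-\sigma\im k/|k-\kappa|^2\big).
\end{equation}
If $f$ is bounded in all of $\C_+$, then $s\ln|f(\kappa+se^{i\phi})|\to-\sigma\sin\phi$ as $s\downarrow0$ for a.e.\ $\phi\in(0,\pi)$. This is the Ahlfors--Heins theorem \cite[Ch.~7]{B}.

\section{Spectral functions}\label{specsec}

\subsection{Solutions of finite energy}
The following is our only standing assumption.

\begin{assumption}\label{ass}
$u_0-2\pi N_x\in H^1(\R_+)$, $u_1\in L^2(\R_+)$, $g:=g_0-2\pi N_t\in H^1(\R_+)$, and $u_0(0)=g_0(0)$.
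\end{assumption}

We write
\[
w=u-2\pi N_x,\qquad u_\pm=u_t\pm u_x,\qquad \E_\pm=\tfrac12u_\pm^2+1-\cos u,\qquad \E=\tfrac12(\E_++\E_-),
\]
so that $\E$ is the energy density.

\begin{lemma}\label{pde}
Problem \eqref{sg}--\eqref{data} has a unique solution with $w\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$. The integral $\int_0^\infty\E(x,t)\,dx$ is bounded in $t$, and $g_1\in L^2(\R_+)$.
\end{lemma}

\begin{proof}
The equation reads $(\partial_t\mp\partial_x)u_\pm=-\sin u$, with $u_-=2g_0'-u_+$ at $x=0$. Since $\sin$ is Lipschitz, integration along characteristics and Picard iteration give a unique global solution. The functions $u_\pm$ have traces in $L^2_{\rm loc}$ on vertical lines. The solution and its traces depend continuously on the data, so identities for smooth solutions extend to $u$ by density. One such identity is
\[
\frac{d}{dt}\int_0^\infty\E_\pm\,dx=\mp\Big(\tfrac12(g_0'\pm g_1)^2-(1-\cos g)\Big).
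\]
Since $g\in L^2$, the upper sign shows that $\int\E_+dx$ is bounded and that $g_0'+g_1\in L^2$. Hence $g_1\in L^2$, and the lower sign bounds $\int\E_-dx$.
\end{proof}

\subsection{Lax pair}
We use the Lax pair of \cite{HL} in the form $\psi_x=\mathsf U\psi$, $\psi_t=\mathsf V\psi$, where
\[
\mathsf U=-i\theta_1\sigma_3+Q(k),\qquad \mathsf V=-i\theta_2\sigma_3+Q(-k),\qquad Q(k)=-\frac{iu_+}{4}\sigma_2+\frac{i}{4k}(\sigma_u-\sigma_3).
\]
For points $p,p'$ of the quarter plane, let $T(p,p')$ be the transfer matrix, so that $\psi(p)=T(p,p')\psi(p')$. It is defined by integration along horizontal and vertical segments, and it does not depend on the path. It is symmetric and analytic in $k\ne0$, has determinant $1$, and is unitary for real $k$. The gauge change $\psi=R_u\hat\psi$ turns $(\mathsf U,\mathsf V)$ into $(\mathsf U,-\mathsf V)$ with the substitution
\begin{equation}\label{gauge}
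(k,u,u_+)\mapsto(-1/k,-u,u_-).
\end{equation}

The Hermitian parts of $\mathsf U$ and $\mathsf V$ are $\frac14\im k\,(\sigma_3\pm|k|^{-2}\sigma_u)$. For $k\in\C_+$ the first has norm at most $\im\theta_1$. At $x=0$ the second has norm at most $|\im\theta_2|+h(t,k)$, where
\begin{equation}\label{hdef}
h=\sqrt{(\im\theta_2)^2+\Big(\frac{g\im k}{4|k|}\Big)^2}-|\im\theta_2|\le\min\Big\{\frac{|g|\im k}{4|k|},\ \frac{g^2\im k}{8\,|1-|k|^2|}\Big\}.
\end{equation}
Consequently
\begin{equation}\label{Tbound}
\begin{aligned}
\|T((x,t),(x',t))\|&\le e^{|x-x'|\im\theta_1},\\
\|T((0,t),(0,t'))\|&\le \exp\Big(|t-t'||\im\theta_2|+\Big|\int_{t'}^th\Big|\Big).
\end{aligned}
\end{equation}

\subsection{Eigenfunctions}
Define
\begin{align*}
\Psi(x,t,k)=\begin{pmatrix}b\\a\end{pmatrix}(x,t,k)&=\lim_{X\to\infty}e^{i\theta_1(X-x)}T((x,t),(X,t))e_2,&&k\in\C_+,\\
\Phi(0,t,k)&=\lim_{s\to\infty}e^{-i\theta_2(s-t)}T((0,t),(0,s))e_1,&&k\in D_2,\\
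\tilde\Phi(t,k)&=\lim_{s\to\infty}e^{i\theta_2(s-t)}T((0,t),(0,s))e_2,&&k\in D_1,
\end{align*}
and
\[
\Phi(x,t,k)=e^{i\theta_1x}T((x,t),(0,t))\Phi(0,t,k),\qquad Y(x,t,k)=e^{i\theta_1x}T((x,t),(0,t))e_1.
\]
We often omit the argument $k$. Let $\varepsilon(t)^2=\int_t^\infty\E(0,s)\,ds$, which tends to $0$ by Lemma \ref{pde}.

\begin{lemma}\label{jost}
The limits exist locally uniformly in $k$ and have the following properties.
\begin{enumerate}
\item[$(a)$] $|\Psi|\le1$, $|Y|\le1$, and $|\Phi|,|\tilde\Phi|\le\exp\int_t^\infty h$.
\item[$(b)$] $\Psi(X,t)\to e_2$ as $X\to\infty$, while $\Phi(0,t)\to e_1$ and $\tilde\Phi(t)\to e_2$ as $t\to\infty$.
\item[$(c)$] $\Psi e^{i\theta}$ and $\Phi e^{-i\theta}$ are nonvanishing solutions of the Lax pair.
\item[$(d)$] Uniformly for $x,t\geq 0$ and $y\ge2$,
\begin{gather*}
\Psi(x,t,iy)=\begin{pmatrix}O(y^{-1/2})\\1+O(y^{-1})\end{pmatrix},\qquad R_w^{-1}\Psi(x,t,i/y)=\begin{pmatrix}O(y^{-1/2})\\1+O(y^{-1})\end{pmatrix},\\
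\tilde\Phi_2(t,iy)=1+O(\varepsilon(t)y^{-1}),\qquad R_g^{-1}\Phi(0,t,i/y)=\begin{pmatrix}1+O(\varepsilon(t)y^{-1})\\O(\varepsilon(t)y^{-1/2})\end{pmatrix}.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Tbound}, the approximants of $\Psi$ have length at most $1$. Their entries solve
\begin{equation}\label{volterra}
\begin{aligned}
b(x)&=-\int_x^Xe^{2i\theta_1(x'-x)}(Q_{11}b+Q_{12}a)\,dx',\\
a(x)&=1-\int_x^X(Q_{21}b+Q_{22}a)\,dx'.
\end{aligned}
\end{equation}
The Cauchy--Schwarz and Young inequalities give, with norms taken over $(x,X)$,
\begin{equation}\label{vest}
|b(x)|\le C\frac{\|Q\|_2}{\sqrt{\im\theta_1}},\qquad|a(x)-1|\le C\frac{\|Q\|_2^2}{\im\theta_1}+\|Q_{22}\|_1.
\end{equation}
Here $\|Q\|_2^2\le C(1+|k|^{-2})\int\E$ and $\|Q_{22}\|_1\le\int\E/(4|k|)$. Thus the approximants are close to $e_2$ for large $x$. The operators that carry them to smaller $x$ are contractions, so they converge. The limit satisfies \eqref{volterra} and \eqref{vest} with $X=\infty$. The same argument in the variable $t$ applies to $\Phi$ and $\tilde\Phi$. This proves $(a)$, $(b)$, and, in view of \eqref{gauge}, also $(d)$.

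In $(c)$, only the $t$-equation for $\Psi$ needs proof. Choose $X_n\to\infty$ with $\int_0^t\E(X_n,s)\,ds\to0$. Then $T((X_n,t),(X_n,0))\to e^{-i\theta_2t\sigma_3}$, and path independence gives $T((x,t),(x,0))\Psi(x,0)=e^{i\theta_2t}\Psi(x,t)$.
\end{proof}

By $(c)$, the function
\[
d(k)=\det(\Phi,\Psi),\qquad k\in D_2,
\]
does not depend on $(x,t)$. For a.e.\ $k\in(-1,1)$ we also define $c(k)=\overline{\Phi(0,0,k)}^{\,T}\Psi(0,0,k)$ and $r=\bar c/d$ by means of boundary values. These are the functions $d$, $c$, $r$ of \cite{HL} whenever the latter are defined.

\subsection{Multi-solitons}\label{multisec}
We use the dressing method \cite{ZS} in a form that allows multiple and infinitely many zeros. Call an analytic $2\times2$ matrix function $P$ on $\C_+$ {\it admissible} if its columns have length at most $1$, $\det P$ is a Blaschke product, and $P(iy)e_2\to e_2$ as $y\to\infty$.

\begin{lemma}[Rigidity]\label{rigid}
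If $P$ and $P'$ are admissible, $\det P=\det P'$, and $P'P^{-1}$ has no poles, then $P=P'$.
\end{lemma}

\begin{proof}
By Hadamard's inequality, $P$ and $P'$ are unitary a.e.\ on $\R$. The matrix $P'P^{-1}$ is bounded, because division by a Blaschke product preserves boundedness when no poles are created. It is therefore a contraction of determinant $1$. So it is unitary throughout $\C_+$, and hence constant. An element of $SU(2)$ that fixes $e_2$ is the identity.
\end{proof}

We check the absence of poles in the following way. Suppose that $\det P$ has a zero of order $n$ at $\lambda$, and that $P\binom1{-f}$ and $P'\binom1{-f}$ both vanish to order $n$ at $\lambda$ for some analytic $f$. Then $P'P^{-1}$ is analytic at $\lambda$. To see this, use the basis $\binom1{-f},e_2$ and divide the first columns by $(k-\lambda)^n$.

{\it Soliton data} $(Z,\gamma)$ consist of a set $Z\subset\C_+$ with multiplicities $n_\lambda$, invariant under $\lambda\mapsto-\bar\lambda$ and such that $\sum n_\lambda(1+|\lambda|^{-2})\im\lambda<\infty$, and a symmetric function $\gamma$ that is analytic and nonzero near each $\lambda\in Z$. Put $B_\lambda=(k-\lambda)/(k-\bar\lambda)$ and $B=\prod B_\lambda^{n_\lambda}$.

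\begin{lemma}\label{Plemma}
For each $(x,t)\in\R^2$ there is a unique admissible $P$ with $\det P=B$ and
\begin{equation}\label{vanish}
P(k)\begin{pmatrix}1\\-\gamma e^{2i\theta}\end{pmatrix}=O((k-\lambda)^{n_\lambda}),\qquad\lambda\in Z.
\end{equation}
The limit $P(0)=\lim_{y\downarrow0}P(iy)$ is real orthogonal and continuous in $(x,t)$, and
\begin{equation}\label{equi}
\|P(iy)-I\|\le\frac2y\sum n_\lambda\im\lambda,\qquad\|P(iy)-P(0)\|\le2y\sum n_\lambda\frac{\im\lambda}{|\lambda|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Start from $P=I$ and insert the zeros one at a time. Suppose $\det P$ and the left side of \eqref{vanish} vanish to order $j<n_\lambda$ at $\lambda$, the former exactly. Then the latter has a nonzero Taylor coefficient of order $j$. Let $\Pi$ be the orthogonal projection onto this vector, and replace $P$ by $(I+(B_\lambda-1)\Pi)P$. This raises both orders by one and preserves the earlier conditions.

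Each factor is a contraction at distance $2\im\lambda/|k-\bar\lambda|$ from $I$. So the product converges uniformly in $(x,t)$, locally in $\C_+$ and on the closed imaginary half-axis, and \eqref{equi} holds. Uniqueness follows from Lemma \ref{rigid}. It implies that $P$ is symmetric, so the unitary matrix $P(0)$ is real.
\end{proof}

Let $P_n$ be a sequence of such matrices whose data have bounded sums and whose determinants converge to a Blaschke product $B$. By \eqref{equi}, a subsequence converges, also at $k=0$, to an admissible matrix. Lemma \ref{rigid} gives the following principle:
\begin{equation}\label{degen}
\parbox{.82\textwidth}{\it If the first (second) column of the limit is divisible by $B$, then the limit is $\diag(B,1)$ (respectively $\diag(1,B)$), and $P_n(0)e_2\to\pm e_2$.}
\end{equation}
These two cases occur as $x\to+\infty$ and $x\to-\infty$. We may thus define the {\it multi-soliton} $W=W[Z,\gamma]$ as the continuous real function such that
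\[
P(x,t,0)e_2=R_{W(x,t)}e_2,\qquad W(+\infty,t)=0.
\]
Its {\it charge} is the integer $q=-W(-\infty,t)/(2\pi)$.

For finite $Z$, the function $W$ is the classical solution of \eqref{sg} obtained by dressing $u=0$; cf.\ \cite[Sec.~11]{HL}. One simple imaginary zero gives the kink or antikink $W=-4\arctan(\gamma(\lambda)e^{2i\theta(x,t,\lambda)})$, and a pair $\lambda,-\bar\lambda$ gives a breather. For a symmetric subset $Z'\subset Z$, we may insert the zeros in $Z'$ first. The bound for the remaining factors and continuity in $x$ then give
\begin{equation}\label{trunc}
\sup_{\R^2}|W[Z,\gamma]-W[Z',\gamma]|\le C\sum_{Z\setminus Z'}n_\lambda\frac{\im\lambda}{|\lambda|},
\end{equation}
provided that the sum is small. In particular, every $W$ is a uniform limit of finite multi-solitons.

\begin{lemma}\label{charge}
$(a)$ If $Z$ lies on the circle $|k|=k_0(v)$, then $W(x,t)\to0$ mod $2\pi$ as $t\to\infty$ with $|x-vt|/\ln t\to\infty$.

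$(b)$ Suppose $Z$ has at most one imaginary point. If there is such a point $\lambda$ and $n_\lambda$ is odd, then $q=\sgn\gamma(\lambda)$. Otherwise $q=0$.
\end{lemma}

\begin{proof}
$(a)$ We have $\im\theta(x,t,\lambda)=(x-vt)\im\theta_1(\lambda)$, and $k$-derivatives cost only powers of $|x|+t$. So at each $\lambda\in Z$ all Taylor coefficients of $e^{2i\theta}$, or all those of $e^{-2i\theta}$, tend to zero. Now apply \eqref{vanish} and \eqref{degen}.

$(b)$ By \eqref{trunc} we may assume that $Z$ is finite. By Lemma \ref{rigid} and \eqref{degen}, $P(x,0,0)$ is jointly continuous in $x\in[-\infty,\infty]$ and in the data, also when a multiple zero splits. Hence $q$ is invariant under deformations. Split $Z$ into simple zeros, at most one of them imaginary. Move the others toward the real axis, away from $0$, until \eqref{trunc} applies. What remains is a kink, an antikink, or the zero solution.
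\end{proof}

\section{Main results}\label{mainsec}

Throughout this section, $u$ is the solution with data satisfying Assumption \ref{ass}.

\subsection{Construction of the spectral data}

\begin{theorem}[The spectral function]\label{thA}
The function $d$ extends to a symmetric analytic function on $\C_+$ with $|d|\le1$, and $\Psi(0,t,k)\to d(k)e_2$ locally uniformly in $\C_+$ as $t\to\infty$. The global relation holds in the form
\begin{equation}\label{GR}
\Psi(0,t,k)=d(k)\tilde\Phi(t,k),\qquad k\in D_1.
\end{equation}
Let $Z$ be the set of zeros of $d$, with multiplicities $n_\lambda$. There is an even positive measure $\rho$ on $\R\setminus\{0\}$, whose absolutely continuous part is $-\ln|d(s)|\,ds$, such that $d=d_{(0,\infty)}$, where
\[
d_I(k)=\prod_{\lambda\in Z,\ |\lambda|\in I}B_\lambda(k)^{n_\lambda}\,\exp\Big(\frac i\pi\int_{|s|\in I}\frac{d\rho(s)}{s-k}\Big),\qquad I\subset(0,\infty).
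\]
The measure
\[
\mu(I)=2\sum_{|\lambda|\in I}n_\lambda\im\lambda+\frac1\pi\rho(\{|s|\in I\})
\]
is carried by $(0,1]$ and satisfies $\int s^{-2}d\mu<\infty$. Finally, $\rho(\{\pm1\})=0$.
\end{theorem}

\begin{proof}
See Section \ref{Asec}.
\end{proof}

\subsection{Asymptotics}
Near each zero $\lambda\in D_2$ of $d$, choose a component $j$ with $\Psi_j(0,0,\lambda)\ne0$ and put $\gamma=\Phi_j(0,0)/\Psi_j(0,0)$. We make the same choice at $\lambda$ and $-\bar\lambda$. Then $\gamma(\lambda)\ne0$, and Lemma \ref{jost}$(c)$ gives
\begin{equation}\label{norming}
\Phi(x,t,k)-\gamma e^{2i\theta}\Psi(x,t,k)=O((k-\lambda)^{n_\lambda}).
\end{equation}
For $0<v<1$ and $k_0=k_0(v)$, the solitons of speed $v$ are
\[
W_v=W[Z_v,\gamma_v],\qquad Z_v=Z\cap\{|k|=k_0\},\qquad\gamma_v=\gamma\,\frac{d_{(0,k_0)}}{d_{(k_0,1]}}.
\]
These are exact solutions with fixed parameters. Only countably many are nonzero, and $\sum_vW_v$ converges uniformly by \eqref{trunc}.

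The zeros $Z_0=Z\cap\{|k|=1\}$ give solitons of speed zero. The boundary keeps acting on them, so their parameters depend on time. Surround the points $\lambda\in Z_0$ by disjoint closed disks $\Delta_\lambda$ of radius at most $\frac12\im\lambda$, placed symmetrically and containing no other zeros of $d$. By Hurwitz's theorem, $a(0,t,\cdot)$ has exactly $n_\lambda$ zeros in $\Delta_\lambda$ for $t\ge t_\lambda$, and they converge to $\lambda$. We take $t_\lambda=t_{-\bar\lambda}$, with only finitely many $t_\lambda$ in any bounded set. Let $Z_0(t)$ consist of these zeros for all $\lambda$ with $t_\lambda\le t$, and put
\[
W_0(x,t)=W\Big[Z_0(t),\ \frac{d_{(0,1)}\,e^{-2i\theta_2t}}{b(0,t,\cdot)}\Big](x,t).
\]
At each time this is the profile of a finite multi-soliton. It vanishes if $Z_0$ is empty.

\begin{theorem}[Soliton resolution]\label{thB}
As $t\to\infty$,
\begin{equation}\label{res}
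\sup_{x\ge0}\Big|u(x,t)-2\pi N_x-\sum_{0\le v<1}W_v(x,t)\Big|\to0.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[$(a)$] $u(x,t)\to2\pi N_x$ whenever $t\to\infty$ and $\liminf x/t\ge1$.
\item[$(b)$] $u(x,t)\to2\pi N_t$ whenever $t\to\infty$ and $x$ stays bounded. If $Z_0$ is empty, this holds whenever $t\to\infty$ and $x/t\to0$.
\item[$(c)$] For large $t$, the topological charge $N_x-N_t$ is the sum of the charges of the $W_v$. If $d(i)\ne0$, then
\[
N_x-N_t=\sum\sgn\gamma_{v(\lambda)}(\lambda),\qquad v(\lambda)=\frac{1-|\lambda|^2}{1+|\lambda|^2},
\]
where the sum runs over the imaginary zeros $\lambda$ of $d$ of odd multiplicity.
\end{enumerate}
\end{theorem}

\begin{proof}
See Sections \ref{limsec}--\ref{solsec}.
\end{proof}

\begin{theorem}[Threshold for solitons of speed zero]\label{thC}
Suppose $|g(t)|\le c_*/(1+t)+f(t)$ with $f\in L^1(\R_+)$. Then $n_\lambda\le\frac{c_*}4\im\lambda$ for every $\lambda\in Z_0$. In particular, if $c_*<4$, then $Z_0$ is empty and $W_0=0$. This last statement is false for $c_*=4$.
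\end{theorem}

\begin{proof}
See Section \ref{Asec}.
\end{proof}

For a.e.\ $\zeta\in(0,1)$, put $k_0=k_0(\zeta)$ and
\[
\nu=-\frac1\pi\ln|d(k_0)|=\frac1{2\pi}\ln(1+|r(k_0)|^2),\qquad\mathcal A=2\sqrt{\frac{2(1+k_0^2)\nu}{k_0}}.
\]
The two expressions for $\nu$ agree by \eqref{real} below.

\begin{theorem}[Energy and radiation]\label{thD}
The following hold as $t\to\infty$.
\begin{enumerate}
\item[$(a)$] The energy tends to $2\int(1+s^{-2})\,d\mu(s)$. If $0<\zeta<1$ and $\mu(\{k_0\})=0$, then
\[
\int_{\zeta t}^\infty\E(x,t)\,dx\to2\int_{(0,k_0)}(1+s^{-2})\,d\mu(s).
\]
\item[$(b)$] For each $L>0$, the function
\[
\zeta\mapsto\min_{\varphi\in\R}\ \frac1{2L\sqrt t}\int_{|x-\zeta t|<L\sqrt t}\Big|\sqrt t\,\sin u(x,t)+\mathcal A\sin\big(\sqrt{t^2-x^2}+\varphi\big)\Big|^2dx
\]
tends to $0$ in measure on $(0,1)$.
\item[$(c)$] Suppose that, for some $\epsilon>0$,
\begin{equation}\label{weight}
\int_0^\infty x^\epsilon\,\E(x,0)\,dx+\int_0^\infty t^\epsilon|g(t)|\,dt<\infty.
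\end{equation}
Then $\delta(k_0)=\lim_{y\downarrow0}(iy)^{-i\nu}d_{(0,k_0)}(k_0+iy)$ exists for a.e.\ $\zeta$, and
\[
\sqrt t\,\sin u(\zeta t,t)+\mathcal A\sin\alpha(\zeta,t)\to0\quad\text{in measure on }(0,1),
\]
where
\[
\alpha=\frac{2tk_0}{1+k_0^2}-\nu\ln\frac{2t}{k_0(1+k_0^2)}-\frac\pi4+\arg r(k_0)+\arg\Gamma(i\nu)+2\arg\delta(k_0).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Sections \ref{ensec}--\ref{radsec}.
\end{proof}

\begin{remark}[Comparison]
Under the hypotheses of \cite{HL}, $Z_0$ is empty and the norming constant used there is $\gamma(\lambda)/d'(\lambda)$. The factor $d_{(0,k_0)}/d_{(k_0,1]}$ accounts for the phase shifts caused by the other solitons and by the radiation. In the solitonless case, an integration by parts turns $\alpha$ into the phase of the Sector III formula of \cite{HL}. Condition \eqref{weight} holds for all Schwartz class data.
\end{remark}

\section{Proof of Theorems \ref{thA} and \ref{thC}}\label{Asec}

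\begin{lemma}\label{unimod}
At every point $(x,t)$, we have $|\Psi|=1$ a.e.\ on $\R$ and $|\Phi|=1$ a.e.\ on $(-1,1)$. Moreover, $\ord_\kappa\Psi=0$ for $\kappa\in\R\setminus\{0\}$, and $\ord_\kappa\Phi=0$ for $0<|\kappa|<1$.
\end{lemma}

\begin{proof}
The matrix $T$ is analytic and unitary at real $k\ne0$, so none of these quantities depends on $(x,t)$. By subharmonicity, $\ln|\Psi(X,0,i)|$ is at most the Poisson integral of the boundary function $\ln|\Psi|\le0$. Since $\Psi(X,0,i)\to e_2$, this function vanishes a.e. If $\ord_\kappa\Psi>0$, then \eqref{ordbound} holds for $\Psi(X,0)$ uniformly in $X$, which contradicts $\Psi(X,0)\to e_2$.

For $\Phi$, argue in the same way with $\Phi(0,t)$, $t\to\infty$, in a half-disk $|k|<R<1$. There $|\Phi(0,t)|\le e^{C\varepsilon(t)^2\im k}$ by \eqref{hdef}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
For $k\in D_1$, the functions $\Psi(0,t)e^{i\theta_2t}$ and $\tilde\Phi(t)e^{i\theta_2t}$ solve the $t$-equation and decay as $t\to\infty$. Their Wronskian is constant, hence zero. So $\Psi(0,t)=\tilde d(k)\tilde\Phi(t)$ for some $\tilde d$, and $\Psi(0,t)\to\tilde d\,e_2$. For $k\in D_2$, Lemma \ref{jost}$(b)$ gives $a(0,t)\to d$. By Vitali's theorem, $b(0,t)\to0$ in $\C_+$, and $a(0,t)$ converges in $\C_+$ to a common extension of $d$ and $\tilde d$. This proves the first assertions and \eqref{GR}.

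By Lemma \ref{jost}$(d)$, $d(iy)=1+O(1/y)$ as $y\to\infty$ and $|d(iy)|=1+O(y)$ as $y\to0$. The canonical factorization of $d$ gives, for some $c_0\ge0$ and some positive measure $\rho$ on $\R$,
\[
-\ln|d(iy)|\ge c_0y+\sum\frac{2n_\lambda y\im\lambda}{|iy-\bar\lambda|^2}+\frac1\pi\int\frac{y\,d\rho(s)}{s^2+y^2}.
\]
By Fatou's lemma, $c_0=0$, $\rho(\{0\})=0$, and $\int(1+s^{-2})\,d\mu<\infty$. Hence $d=d_{(0,\infty)}$. Dominated convergence now shows that, as $y\to\infty$,
\begin{equation}\label{dlim}
y(1-d_I(iy))\to\mu(I),\qquad y(1-|d_I(i/y)|)\to\int_Is^{-2}d\mu,\qquad d_I(i/y)\to\pm1.
\end{equation}

By \eqref{GR}, \eqref{hdef}, and \eqref{Tbound},
\begin{equation}\label{outside}
|\Psi(X,0,k)|\le|d(k)|\exp\Big(2X\im\theta_1+\frac{C\im k}{|k|^2-1}\Big),\qquad k\in D_1.
\end{equation}
Let $I\subset(1,\infty)$ be a compact interval. Then $a(X,0,\cdot)/d_I$ is bounded in $\C_+$, with boundary values of modulus at most $1$. Thus $|a(X,0,\cdot)|\le|d_I|$, and letting $X\to\infty$ gives $\mu(I)=0$.

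Finally, on each ray $k=1+se^{i\phi}$ with $0<\phi<\pi/2$, \eqref{outside} gives $|\Psi(0,0)|\le C_\phi|d|$. By the Ahlfors--Heins theorem, $\ord_1d\le\ord_1\Psi=0$. So $\rho(\{\pm1\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Let $\lambda\in Z_0$ and $k=(1+\eta)\lambda$, with $\eta>0$ small. Then $\im\theta_2$ is comparable to $\eta$. Put $c'=\frac{c_*}4\im\lambda$. The function $s\mapsto\sqrt{(\im\theta_2)^2+s^2}$ is increasing and $1$-Lipschitz for $s\geq0$, so \eqref{hdef} gives
\[
h(t,k)\le|f(t)|+\min\Big\{\frac{c'}{1+t},\ \frac{C}{\eta(1+t)^2}\Big\},\qquad\int_0^\infty h\,dt\le c'\ln\frac1\eta+C.
\]
By \eqref{GR} and Lemma \ref{jost}$(a)$, $|\Psi(0,0,k)|\le C\eta^{-c'}|d(k)|$. Since $\Psi(0,0,\lambda)\ne0$, it follows that $n_\lambda\le c'$.

For the last assertion, consider the well-known solution
\[
u(x,t)=4\arctan\frac{t}{\cosh x}.
\]
It has $N_x=0$, $N_t=1$, and $|g(t)|=4\arctan(1/t)=4/(1+t)+O((1+t)^{-2})$. Since $u(\ln2t,t)\to\pi$, Theorem \ref{thB}$(b)$ shows that $Z_0$ is not empty. (The proof of Theorem \ref{thB} does not use Theorem \ref{thC}.)
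\end{proof}

\section{Proof of Theorem \ref{thB}: Limits of the eigenfunctions}\label{limsec}

\subsection{Overview}
Let $p_n=(x_n,t_n)$, with $x_n\geq0$, $t_n\to\infty$, and $x_n/t_n\to v\in[0,\infty]$. Put $k_0=k_0(v)$. After passing to a subsequence,
\[
Y(p_n)\to F,\qquad\Psi(p_n)\to G
\]
locally uniformly in $\C_+$. Then $|F|,|G|\le1$, and $\det(F,G)=\lim a(0,t_n)=d$. Since $|Y(p_n)-\Phi(p_n)|\le|e_1-\Phi(0,t_n)|$, we also have $\Phi(p_n)\to F$ in $D_2$.

We show that the part of $d$ outside the circle $|k|=k_0$ divides $F$, that the part inside divides $G$, and that the atoms at $\pm k_0$ are shared between $F$ and $G$. What is left is an admissible matrix, which is identified in Section \ref{solsec}.

For a column vector $\psi$, let $\psi^\perp$ be the row $(\psi_2,-\psi_1)$. Any two solutions $\phi,\psi$ of the Lax pair satisfy
\[
\det(\phi,\psi)\,T(p,p_*)=\phi(p)\psi(p_*)^\perp-\psi(p)\phi(p_*)^\perp.
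\]
With $p=(x,t)$ and $\Theta=\theta(p)-\theta(p_*)$, this gives
\begin{align}
d\,T(p,p_*)&=e^{-i\Theta}\Phi(p)\Psi(p_*)^\perp-e^{i\Theta}\Psi(p)\Phi(p_*)^\perp,\label{I}\\
a(0,t)\,e^{i\Theta}T(p,p_*)&=Y(p)\Psi(p_*)^\perp-e^{i\Theta+i\theta_1x}\Psi(p)\big(T(p_*,(0,t))e_1\big)^\perp,\label{II}
\end{align}
for $k\in D_2$ and $k\in\C_+$, respectively. We also note that
\begin{equation}\label{imtheta}
\im\theta(x,t,k)=\frac{\im k}4\Big(x+t-\frac{t-x}{|k|^2}\Big).
\end{equation}

\subsection{Division away from the circle}

\begin{lemma}\label{division}
Let $\Omega=\C_+\cap\{R_1<|k|<R_2\}$ with $0<R_1<R_2<\infty$. Let $d_n\to d$ be analytic in $\C_+$ with $|d_n|\le1$. Let $K_n$ be matrix functions, analytic near $\bar\Omega$ and unitary on $\R$. If $d_nK_n$ is uniformly bounded in $\Omega$ and converges to $H$, then $\|H\|\le|d|e^{C\im k}$ in every strictly smaller half-annulus.
\end{lemma}

\begin{proof}
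Suppose $\|d_nK_n\|\le C_0$, where $C_0\ge1$. Let $h_n$ be the Poisson integral in $\Omega$ of the function equal to $\ln(C_0/|d_n|)$ on the two arcs and to $0$ on the real segments. Since $\ln\|K_n\|$ is subharmonic and $\ln(C_0/|d_n|)$ is superharmonic and nonnegative,
\[
\ln\|K_n\|\le h_n\le\ln(C_0/|d_n|).
\]
So the $h_n$ are bounded at a point where $d\ne0$. They are nonnegative, harmonic, and zero on the real segments. By the boundary Harnack inequality, $h_n\le C\im k$ in the smaller half-annulus, uniformly in $n$.
\end{proof}

\begin{lemma}\label{order}
In $\C_+$ we have $|F|\le|d_{(k_0,1]}|$ and $|G|\le|d_{(0,k_0)}|$.
\end{lemma}

\begin{proof}
The first inequality is trivial if $v=0$. Let $v>0$, $p_*=(X,0)$, and $\Omega=\C_+\cap\{k_0+\eta<|k|<2\}$. By \eqref{Tbound}, the last term in \eqref{II} at $p=p_n$ is bounded in $\Omega$ by
\[
\exp\Big(-2\min\{x_n\im\theta_1,\ \im\theta(p_n)\}+C\Big(X+\int_0^{t_n}|g|\Big)\im k\Big).
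\]
We have $\int_0^t|g|=o(t)$. By \eqref{imtheta}, the bound is therefore at most $e^{-c't_n\im k}$ for large $n$, with $c'>0$. Lemma \ref{division} applies with $d_n=a(0,t_n)$, $K_n=e^{i\Theta}T(p_n,p_*)$, and $H=F\Psi(X,0)^\perp$.

Let $I=[k_0+2\eta,1]$, and let $\Omega'$ be a smaller half-annulus whose radii enclose $I$ strictly. In $\Omega'$, the function $F\Psi(X,0)^\perp/d_I$ is analytic and bounded by $e^{C_X\im k}$. On the arcs of $\Omega'$ it is bounded by a constant $C_1\geq1$ independent of $X$. By the maximum principle it is bounded by $C_1^{\omega}$, where $\omega$ is the harmonic measure of the arcs. Letting $X\to\infty$ gives $|F/d_I|\le C_1^\omega$ in $\Omega'$. Outside $\Omega'$, the function $|d_I|$ is bounded below and equals $1$ on $\R$. Hence $F/d_I$ is bounded in $\C_+$ with boundary values of length at most $1$. So $|F|\le|d_I|$, and we let $\eta\to0$.

The second inequality is trivial if $v\ge1$. For $v<1$, take $p_*=(0,t_*)$ and $\Omega=\C_+\cap\{\eta<|k|<k_0-\eta\}$. In $\Omega$, the function $\Phi$ is uniformly bounded, and $\im\Theta\le-c't_n\im k$ for large $n$. By \eqref{I}, Lemma \ref{division} applies with $d_n=d$, $K_n=e^{-i\Theta}T(p_n,p_*)$, and $H=-G\Phi(0,t_*)^\perp$. We conclude as before, with $I=[2\eta,k_0-2\eta]$ and $t_*\to\infty$.
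\end{proof}

\subsection{Atoms on the circle}
For $0<v<1$, put $\sigma=\rho(\{k_0\})/\pi$ and
\[
S^s(k)=\exp\Big(is\sigma\Big(\frac1{k_0-k}-\frac1{k_0+k}\Big)\Big).
\]
Then $d_{\{k_0\}}$ is the product of $S^1$ and the Blaschke product of $Z_v$. For the other values of $v$ we put $S^s=1$. This is consistent because $\rho$ has no atoms at $0$ and $\pm1$.

\begin{lemma}\label{atoms}
There is an $s\in[0,1]$ such that $|F|\le|d_{(k_0,1]}S^{1-s}|$ and $|G|\le|d_{(0,k_0)}S^s|$. If $x_n-vt_n=o(\sqrt{t_n})$, then $s=1/2$ may be taken.
\end{lemma}

\begin{proof}
We may assume that $0<v<1$ and $\sigma>0$. Write $\ord=\ord_{k_0}$. By Lemma \ref{order} and symmetry, it suffices to show that $\ord F+\ord G=\sigma$, and that $\ord F=\ord G$ under the extra hypothesis. Since $\det(F,G)=d$, we have $\ord F+\ord G\le\sigma$.

Choose a constant row vector $l$ with $\ord(lF)=\ord F$ and $\ord(lG)=\ord G$. By Lemma \ref{unimod}, we can choose a constant column vector $m$ such that $\Psi(0,0)^\perp m$ and $\Phi(0,0)^\perp m$ have order zero. In each case only two proper subspaces must be avoided. Put
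\[
\phi_n=(l\Phi(p_n))(\Psi(0,0)^\perp m),\qquad\psi_n=(l\Psi(p_n))(\Phi(0,0)^\perp m),\qquad\vartheta_n=2\theta(p_n,\cdot).
\]
In a small half-disk about $k_0$, the functions $\phi_n,\psi_n$ are uniformly bounded. Their limits $\phi,\psi$ have orders $\ord F$ and $\ord G$. By \eqref{I} and \eqref{Tbound}, the function $E_n=\phi_n-e^{i\vartheta_n}\psi_n$ satisfies
\begin{equation}\label{Ebound}
|E_n(k)|\le C\exp\Big(-\frac{\sigma\im k}{|k-k_0|^2}+Ct_n\im k\Big).
\end{equation}
On a semicircle $|k-k_0|=y_n=o(t_n^{-1/2})$, the second term in the exponent is negligible compared with the first.

We use the following observation. Let $H_n\to H$ be uniformly bounded and analytic in the half-disk. Suppose that
\begin{equation}\label{semi}
|H_n(k)|\le C\exp\big(-(\sigma-o(1))\im k/|k-k_0|^2\big)\quad\text{for }|k-k_0|=y_n,
\end{equation}
where $y_n\to0$. Then $\ord H\ge\sigma$. This follows from the maximum principle for $H_ne^{i(\sigma-o(1))/(k-k_0)}$ outside the semicircle.

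{\it Translation.} Let $k'=k+1/t_n$ and $\epsilon_n(k)=e^{i(\vartheta_n(k')-\vartheta_n(k))}$. The functions $\epsilon_n$ are uniformly bounded and converge to $\epsilon=e^{2i(v\theta_1'+\theta_2')}$. Put
\[
H_n(k)=\phi_n(k')\psi_n(k)-\epsilon_n(k)\phi_n(k)\psi_n(k')=E_n(k')\psi_n(k)-\epsilon_n(k)E_n(k)\psi_n(k').
\]
The first expression shows that $H_n$ is uniformly bounded and tends to $(1-\epsilon)\phi\psi$. The second expression and \eqref{Ebound} give \eqref{semi} with $y_n=t_n^{-3/4}$. The function $1-\epsilon$ is analytic at $k_0$ and not identically zero, so it has order zero. Hence $\ord\phi+\ord\psi\ge\sigma$.

{\it Reflection.} Suppose $x_n-vt_n=o(\sqrt{t_n})$, and let $\kappa_n=k_0(x_n/t_n)$. Choose $y_n=o(t_n^{-1/2})$ with $\kappa_n-k_0=o(y_n)$. Write $f^\sharp(k)=\overline{f(\kappa_n^2/\bar k)}$. Since $\vartheta_n=\frac12(x_n+t_n)(k+\kappa_n^2/k)$, we have $\vartheta_n^\sharp=\vartheta_n$. Therefore
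\[
H_n:=\phi_n\phi_n^\sharp-\psi_n\psi_n^\sharp=E_n\phi_n^\sharp+e^{i\vartheta_n}\psi_nE_n^\sharp.
\]
Again $H_n$ is uniformly bounded, and \eqref{Ebound} gives \eqref{semi}. So $\ord(\phi\phi^\sharp-\psi\psi^\sharp)\ge\sigma$, where $\sharp$ now refers to the radius $k_0$. This reflection preserves $\im k/|k-k_0|^2$, and hence orders. If $\ord\phi\ne\ord\psi$, the difference would have order $2\min\{\ord\phi,\ord\psi\}<\sigma$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thB}: Solitons}\label{solsec}

We keep the sequence $p_n$ and pass to further subsequences freely. By Lemma \ref{atoms} and Lemma \ref{jost}$(d)$, the matrix
\[
P'=\Big(\frac{F}{d_{(k_0,1]}S^{1-s}},\ \frac{G}{d_{(0,k_0)}S^s}\Big)
\]
is admissible. Its determinant is the Blaschke product of $Z_v$, where $Z_v$ is empty for $v\ge1$. Lemma \ref{jost}$(d)$ and \eqref{dlim} also give
\begin{equation}\label{recover}
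\lim_{y\downarrow0}P'(iy)e_2=\pm\lim_{n\to\infty}R_{w(p_n)}e_2.
\end{equation}
If $Z_v$ is empty, then $P'=I$ by Lemma \ref{rigid}. For $0<v<1$ this shows that
\begin{equation}\label{free}
\Psi(p_n)\to d_{(0,k_0)}e_2,\quad w(p_n)\to0\ \text{mod }2\pi,\qquad\text{if }\mu(\{k_0\})=0.
\end{equation}

\subsection{Speeds $v\ge1$}
Here $P'=I$, so $w(p_n)\to0$ mod $2\pi$ by \eqref{recover}.

\subsection{Speeds $0<v<1$}
Let $P_n$ be the matrix of Lemma \ref{Plemma} at the point $p_n$ for the data $(Z_v,\gamma_vS^{2s-1})$, and let $P_n\to P$. Define $P_n'$ like $P'$, with $\Phi(p_n)$ and $\Psi(p_n)$ in place of $F$ and $G$.

By \eqref{norming}, $P_n'$ satisfies the same conditions \eqref{vanish} as $P_n$. Thus $P_n'P_n^{-1}$ is analytic in a fixed disk about each $\lambda\in Z_v$. It converges uniformly on the boundary of this disk, so $P'P^{-1}$ is analytic at $\lambda$. Lemma \ref{rigid} gives $P'=P$, and \eqref{recover} gives
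\[
w(p_n)-W[Z_v,\gamma_vS^{2s-1}](p_n)\to0\quad\text{mod }2\pi.
\]
If $x_n-vt_n=o(\sqrt{t_n})$, then $s=1/2$ and this multi-soliton is $W_v$. Otherwise $|x_n-vt_n|\ge c'\sqrt{t_n}$ along a subsequence. Then both this multi-soliton and $W_v$ tend to $0$ mod $2\pi$ at $p_n$, by Lemma \ref{charge}$(a)$. In either case, $w(p_n)-W_v(p_n)\to0$ mod $2\pi$.

\subsection{Speed zero}
For the moment let $v$ be arbitrary. Let $P_n$ be the matrix that defines $W_0(p_n)$, and let $P_n\to P$. By dominated convergence, $\det P$ is the Blaschke product of $Z_0$. Put $M_n=(Y(p_n),\Psi(p_n)/d_{(0,1)})$. The identity
\[
b(0,t)Y(x,t)-e^{2i\theta_1x}\Psi(x,t)=-a(0,t)\,e^{i\theta_1x}T((x,t),(0,t))e_2
\]
shows that $M_n$ satisfies the same conditions \eqref{vanish} as $P_n$. For large $n$, the determinants of $M_n$ and $P_n$ have the same zeros in $\Delta_\lambda$. So $M_nP_n^{-1}$ and its inverse are analytic there. Passing to the limit on $\partial\Delta_\lambda$, we obtain
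\begin{equation}\label{equiv}
P=K_\lambda\cdot(F,\ G/d_{(0,1)})\quad\text{in }\Delta_\lambda,\qquad K_\lambda^{\pm1}\text{ analytic}.
\end{equation}
We draw three conclusions.

First, let $v=0$. Then $(F,G/d_{(0,1)})=P'$, so $P=P'$ by Lemma \ref{rigid}. Hence $w(p_n)-W_0(p_n)\to0$ mod $2\pi$.

Second, let $v>0$. Then $F$ vanishes to order $n_\lambda$ at each $\lambda\in Z_0$, by Lemma \ref{order}. By \eqref{equiv} and \eqref{degen}, $W_0(p_n)\to0$ mod $2\pi$.

Third, let $x_n\le L$. Then $|G|\le e^{2L\im\theta_1}|d|$, by \eqref{Tbound} and Theorem \ref{thA}. So $G$ vanishes to order $n_\lambda$ at each $\lambda\in Z_0$, and again $W_0(p_n)\to0$ mod $2\pi$. This argument also covers $x_n<0$, if for $x<0$ we set $Y=e_1$ and $\Psi=(e^{-2i\theta_1x}b(0,t),\,a(0,t))^T$.

\subsection{Final steps}
By Lemma \ref{charge}$(a)$ and the second conclusion above, $W_{v'}(p_n)\to0$ mod $2\pi$ for every $v'\in[0,1)$ other than $v$. Since the series converges uniformly, $w-\sum_{v'}W_{v'}$ tends to $0$ mod $2\pi$ along a subsequence of every sequence with $t_n\to\infty$. The convergence mod $2\pi$ is therefore uniform in $x\ge0$. The difference is continuous in $x$ and vanishes at $x=+\infty$, so \eqref{res} follows. The same continuity argument, applied to the case $v\geq1$, proves $(a)$.

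Let $q_v$ be the charge of $W_v$. By \eqref{trunc}, only finitely many $q_v$ are nonzero. For $v>0$, Lemma \ref{charge}$(a)$ and continuity in $x$ give $W_v\to-2\pi q_v$ uniformly on $x\le o(t)$. The third conclusion above gives $W_0+2\pi q_0\to0$ uniformly on $x\le L$. So $u$ is asymptotically independent of $x$ in the regions of part $(b)$. Since $u(0,t)\to2\pi N_t$, this proves $(b)$ and the identity $N_x-N_t=\sum q_v$. If $d(i)\ne0$, then $Z_0(t)$ has no imaginary points, and Lemma \ref{charge}$(b)$ completes the proof of $(c)$. \qed

\section{Proof of Theorem \ref{thD}: Energy}\label{ensec}

Let $k=iy$ with $y\ge2$. Then $Q_{22}=(1-\cos u)/(4y)$. Up to errors that are $O(1/y)$ in $L^2$, we have $Q_{21}=-Q_{12}=u_+/4$ and $Q_{11}=0$. The kernel in \eqref{volterra} is $e^{-(y+1/y)(x'-x)/2}$. Hence, for fixed $t$, we have $2yb\to u_+$ in $L^2$ as $y\to\infty$, and
\begin{equation}\label{trace}
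4y(1-a(0,t,iy))\to\int_0^\infty\E_+(x,t)\,dx.
\end{equation}
This is the usual trace formula. Since $|\Psi|\le1$, Young's inequality also gives
\[
\|b\|_{L^2(x_1,x_2)}\le\frac1{2y}\|u_+\|_{L^2(x_1,x_2+1)}+\frac C{y^2}.
\]
Therefore, uniformly in $t$ and $0\le x_1<x_2\le\infty$,
\begin{equation}\label{local}
4y\,|a(x_2,t,iy)-a(x_1,t,iy)|\le\int_{x_1}^{x_2+1}\E_+(x,t)\,dx+\frac Cy.
\end{equation}

By \eqref{GR} and Lemma \ref{jost}$(d)$, $y|a(0,t,iy)-d(iy)|\le C\varepsilon(t)$. With \eqref{trace} and \eqref{dlim}, this gives
\[
\int_0^\infty\E_+\,dx\to4\mu((0,1]).
\]
Now suppose $\mu(\{k_0\})=0$. Apply \eqref{local} to the intervals $(0,\zeta t-1)$ and $(\zeta t,\infty)$. Let $t\to\infty$ using \eqref{free}, and then let $y\to\infty$. We obtain
\[
\liminf_{t\to\infty}\int_0^{\zeta t}\E_+\,dx\ge4\mu((k_0,1]),\qquad\liminf_{t\to\infty}\int_{\zeta t}^\infty\E_+\,dx\ge4\mu((0,k_0)).
\]
The two lower bounds add up to the limit of the total, so both are limits.

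By \eqref{gauge}, the estimates \eqref{trace} and \eqref{local} also hold for $\E_-$ and $\hat a=(R_w^{-1}\Psi)_2$ at $k=i/y$. For large $y$, Lemma \ref{jost}$(d)$ and $d=\det(\Phi,\Psi)$ give $y\big|\hat a(0,t,i/y)-|d(i/y)|\big|\le C\varepsilon(t)$. Also, \eqref{free} gives $\hat a(\zeta t,t,i/y)\to|d_{(0,k_0)}(i/y)|$. The same argument thus applies to $\E_-$, with $s^{-2}d\mu$ in place of $d\mu$. This proves $(a)$.

In particular, the measures $t\E_+(\zeta t,t)\,d\zeta$ converge weakly to the image $\mu_+$ of $4\mu$ under the map $k_0\mapsto\zeta$. Since $|d\zeta/dk_0|=4k_0/(1+k_0^2)^2$, the absolutely continuous part of $\mu_+$ has density
\begin{equation}\label{density}
f(\zeta)=\tfrac14(1+k_0^2)\mathcal A^2.
\end{equation}

\section{Proof of Theorem \ref{thD}: Radiation}\label{radsec}

\subsection{Local model}
For $r\in\C$, put $\nu=\frac1{2\pi}\ln(1+|r|^2)$, $\beta=\sqrt\nu\,e^{i(\pi/4-\arg r-\arg\Gamma(i\nu))}$, and
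\[
J^r(\vartheta)=\begin{pmatrix}1&-\bar re^{-i\vartheta}\\-re^{i\vartheta}&1+|r|^2\end{pmatrix}.
\]
We use the parabolic cylinder model of Its \cite{I}. The following form is the exact solution on the cross in \cite[Sec.~9]{HL}, multiplied by $z^{-i\nu\sigma_3}$, with its triangular jumps moved back to the real axis.

\begin{lemma}\label{pc}
There is a bounded analytic function $N^r:\C\setminus\R\to SL_2(\C)$ such that $N^r(z)=\sigma_2\overline{N^r(\bar z)}\sigma_2$, $N^r(z-i0)=N^r(z+i0)J^r(z^2/2)$ for $z\in\R$, and
\[
N^r(z)=\Big(I-\frac iz\begin{pmatrix}0&\beta\\\bar\beta&0\end{pmatrix}+O(z^{-2})\Big)z^{-i\nu\sigma_3},\qquad z\to\infty,\quad\frac\pi4<\arg z<\frac{3\pi}4.
\]
It depends continuously on $r$, and the bounds are uniform for bounded $r$.
\end{lemma}

Let $\Psi^\dagger=(\bar a,-\bar b)^T$. By Lemma \ref{unimod}, the matrix $(\Psi^\dagger,\Psi)$ lies in $SU(2)$ for a.e.\ real $k$. Expanding $\Phi(0,0)$ in this basis and applying $T\in SU(2)$, we find
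\begin{equation}\label{real}
\Phi=d\,\Psi^\dagger+\bar c\,e^{2i\theta}\Psi,\qquad|c|^2+|d|^2=1,\qquad\text{for a.e. }k\in(0,1).
\end{equation}
Given $\zeta$ with $d(k_0)\ne0$, put $\theta_0=\theta(x,t,k_0)$ and
\[
M(x,t,k)=e^{i\theta_0\sigma_3}\big(\Phi/d(k_0),\ \Psi\big)e^{-i\theta_0\sigma_3},\qquad k\in D_2.
\]
Extend $M$ to the lower half-disk by $M(k)=\sigma_2\overline{M(\bar k)}\sigma_2$. It is bounded near $k_0$, uniformly in $(x,t)$. For real $k$ near $k_0$, \eqref{real} gives
\begin{equation}\label{jump}
\begin{gathered}
M(k-i0)=M(k+i0)J^{r(k_0)}(2\theta-2\theta_0)+O(\omega_\zeta(k)),\\
\omega_\zeta(k):=|d(k)-d(k_0)|+|c(k)-c(k_0)|.
\end{gathered}
\end{equation}

By the theorems of Lusin and Egorov, there are compact sets $K\subset(0,1)$, of measure arbitrarily close to $1$, with the following properties:
\begin{itemize}
\item the singular part of $\mu_+$ gives no mass to $K$;
\item $c(k_0)$ and $d(k_0)$ are continuous on $K$, and $d(k_0)\ne0$ there;
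\item $\eta^{-1}\int_{|k-k_0|<\eta}\omega_\zeta(k)\,dk\to0$ as $\eta\to0$, uniformly for $\zeta\in K$.
\end{itemize}
For $\Lambda>0$, let $K_t$ be the set of $\zeta\in K$ such that
\begin{equation}\label{max}
\int_{|x-\zeta t|<R}\E(x,t)\,dx\le\frac{\Lambda R}t\quad\text{for all }R>0.
\end{equation}
By the Hardy--Littlewood maximal inequality, $|K\setminus K_t|\le C/\Lambda$.

Take $t=t_n\to\infty$ and $\zeta=\zeta_n\in K_t$ with $\zeta_n\to\zeta_*$. We suppress the index $n$, and $r,\nu,\beta$ are evaluated at $\zeta_*$ in limiting formulas. Put
\[
\ell=\sqrt{k_0(1+k_0^2)/2},\qquad s=\sqrt t\,k_0^3/\ell^3,\qquad x=\zeta t+s\xi,\qquad k=k_0+\ell z/\sqrt t.
\]
Taylor expansion gives, locally uniformly in $\xi$ and $z$,
\[
2\theta-2\theta_0\to\tfrac12z^2+\xi z,\qquad2\theta_0-\tau\to\tfrac12\xi^2,\qquad\text{where }\tau=\sqrt{t^2-x^2}.
\]

\begin{lemma}\label{blowup}
Along a subsequence there is a constant $\chi$ with $|\chi|=1$ such that $M(\zeta t,t,k)\to\diag(\bar\chi,\chi)N^r(z)$ for $z\in\C_+$, and
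\[
s\,Q_{12}(x,t,k_0)\,e^{i\tau}\to\beta\bar\chi^2\quad\text{weakly in }L^2_{\rm loc}(d\xi).
\]
\end{lemma}

\begin{proof}
By \eqref{max}, the function $sQ_{12}(x,t,k_0)e^{2i\theta_0}$ has $L^2(-R,R)$ norm at most $C\sqrt R$ in the variable $\xi$, and $sQ_{11}\to0$ in $L^1_{\rm loc}$. Let $q(\xi)$ be a weak limit of the former. The second column $(e^{2i\theta_0}b,a)^T$ of $M$ is bounded and equicontinuous in $\xi$. Along a subsequence it converges to a solution $(\mathsf b,\mathsf a)^T(\xi,z)$ of
\begin{equation}\label{zs}
\mathsf b_\xi=-iz\mathsf b+q\mathsf a,\qquad\mathsf a_\xi=-\bar q\,\mathsf b.
\end{equation}
By \eqref{volterra} and \eqref{max}, $\mathsf b(\xi,iy)=O(y^{-1/2})$ as $y\to\infty$, for each $\xi$.

Fix $\xi$, and let $N(\xi,z)$ be a limit of $M$. It is bounded. Its determinant is $1$, because $d(k)/d(k_0)\to1$ by the Lebesgue point property. The boundary values of $M$ converge weak-$*$, and the error in \eqref{jump} tends to $0$ in $L^1_{\rm loc}(dz)$. So $N$ has the jump $J^r(\frac12z^2+\xi z)$. By Liouville's theorem,
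\[
N(\xi,z)=C(\xi)\,e^{i\xi^2\sigma_3/4}N^r(z+\xi)e^{-i\xi^2\sigma_3/4},
\]
and $C(\xi)\in SU(2)$ by symmetry. Since $\mathsf b(\xi,iy)\to0$, we have $C(\xi)=\diag(\overline{\chi(\xi)},\chi(\xi))$. Thus, for $z=iy$ and $y\to\infty$,
\[
z^{-i\nu}\mathsf a=\chi+O(z^{-1}),\qquad z^{-i\nu}\mathsf b=-i\beta\bar\chi e^{i\xi^2/2}z^{-1}+O(z^{-2}),
\]
locally uniformly in $\xi$. Insert this in the integrated form of \eqref{zs}. The second equation shows that $\chi$ is constant. The first then gives $q=\beta\bar\chi^2e^{i\xi^2/2}$.
\end{proof}

\subsection{Proof of $(b)$}
Let $\langle\cdot\rangle$ denote the average over $|x-\zeta t|<L\sqrt t$, and put
\[
\mathcal D(\zeta,t,\varphi)=\tfrac12\Big\langle\big(\sqrt t\sin u+\mathcal A\sin(\tau+\varphi)\big)^2+\big(\sqrt t\,u_++k_0\mathcal A\cos(\tau+\varphi)\big)^2\Big\rangle.
\]
Along the subsequence of Lemma \ref{blowup}, choose
\begin{equation}\label{phi}
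\varphi=2\arg\chi-\frac\pi4+\arg r+\arg\Gamma(i\nu),
\end{equation}
so that $\beta\bar\chi^2=\sqrt\nu\,e^{-i\varphi}$. Since $4Q_{12}=-u_++ik_0^{-1}\sin u$ at $k=k_0$, the lemma gives
\[
\sqrt t\,\big\langle\sin u\,\sin(\tau+\varphi)+k_0u_+\cos(\tau+\varphi)\big\rangle=-4k_0\sqrt t\,\re\big\langle Q_{12}e^{i(\tau+\varphi)}\big\rangle=-\tfrac12(1+k_0^2)\mathcal A+o(1).
\]
The averages of $\sin^2(\tau+\varphi)$ and $\cos^2(\tau+\varphi)$ tend to $\frac12$, because $\zeta_*>0$. Also $\frac12\sin^2u\le1-\cos u$. Expanding the squares and using \eqref{density}, we obtain
\begin{equation}\label{Dbound}
\mathcal D(\zeta,t,\varphi)\le\langle t\E_+\rangle-f(\zeta)+o(1).
\end{equation}
The sequence was arbitrary, so \eqref{Dbound} holds for $\min_\varphi\mathcal D$ uniformly on $K_t$.

The measures $\langle t\E_+\rangle\,d\zeta$ converge weakly to $\mu_+$, and $K$ is compact with $\mu_+(K)=\int_Kf$. Hence
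\[
\limsup_{t\to\infty}\int_{K_t}\min_\varphi\mathcal D\,d\zeta\le\limsup_{t\to\infty}\int_{K\setminus K_t}f\,d\zeta\le\frac{C\max_Kf}\Lambda.
\]
Letting $\Lambda\to\infty$ and then $|K|\to1$ proves $(b)$.

\subsection{Proof of $(c)$}
We first transfer the weights from the data to $c$ and $d$. The comparison of $k$ with $-1/k$ below is a perturbed form of the symmetry behind the linearizable boundary conditions of \cite{F2}.

\begin{lemma}\label{besov}
If \eqref{weight} holds, then $c,d\in W^{\epsilon',1}_{\rm loc}(0,1)$ for some $\epsilon'>0$.
\end{lemma}

\begin{proof}
It suffices to show that $\|\psi(\cdot+\eta)-\psi\|_{L^1}=O(\eta^{\epsilon''})$ for some $\epsilon''>0$, for $\psi=\Psi(0,0,\cdot)$ on compact subsets of $\R\setminus\{0\}$ and for $\psi=\Phi(0,0,\cdot)$ on compact subsets of $(0,1)$. On such sets, $\partial_k\mathsf U$ and $\partial_k\mathsf V$ are bounded and $T$ is unitary. So $\partial_kT(p,p')=O(|p-p'|)$.

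By Lemma \ref{unimod} and \eqref{vest},
\[
\frac1\pi\int_\R\frac{|\Psi(X,0,k)-e_2|^2}{1+k^2}\,dk=2\re(1-a(X,0,i))=O(X^{-\epsilon}).
\]
Since $\Psi(0,0)=e^{i\theta_1X}T((0,0),(X,0))\Psi(X,0)$, the difference in question is $O(X\eta+X^{-\epsilon/2})$. Take $X=\eta^{-1/2}$.

At $x=0$ we have
\[
\mathsf V(k)-\sigma_2\mathsf V(-1/k)\sigma_2=i\theta_1(\sigma_g-\sigma_3)=O(|g|).
\]
Duhamel's formula and \eqref{Tbound} therefore give
\[
\Phi(0,t,k)=i\sigma_2\tilde\Phi(t,-1/k)+O(t^{-\epsilon}),
\]
uniformly for $k\in D_2$ with $|k|$ away from $0$ and $1$. The same holds for the boundary values. By Theorem \ref{thA}, $d(-1/k)$ is analytic and unimodular on $(0,1)$. Using \eqref{GR} and transporting both sides back to time $0$, we find
\[
\Phi(0,0,k)=\mathcal U_t(k)\Psi(0,0,-1/k)+O(t^{-\epsilon}),
\]
where $\mathcal U_t$ is unitary and $\partial_k\mathcal U_t=O(t)$. Take $t=\eta^{-1/2}$.
\end{proof}

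By Lemma \ref{besov} and Fubini's theorem, $\omega_\zeta(k)/|k-k_0|$ is integrable near $k_0$ for a.e.\ $\zeta$. After shrinking $K$, we may assume that its integral over $|k-k_0|<\eta$ tends to $0$ uniformly on $K$ as $\eta\to0$.

At $x=\zeta t$ we have exactly $2\theta-2\theta_0=z(k)^2/2$, where $z(k)=\sqrt{tk_0/k}\,(k-k_0)/\ell$. The function
\[
H(k)=M(\zeta t,t,k)\,N^{r(k_0)}(z(k))^{-1}
\]
is uniformly bounded in a fixed disk about $k_0$. By \eqref{jump}, its additive jump across $\R$ is $O(\omega_\zeta)$. So $H$ is the Cauchy transform of this jump plus a function that is analytic and bounded in a smaller disk. For $0<y,y'\le\eta$, it follows that
\begin{equation}\label{Hcont}
|H(k_0+iy)-H(k_0+iy')|\le C\eta+C\int\omega_\zeta(k)\min\Big\{\frac1{|k-k_0|},\frac\eta{|k-k_0|^2}\Big\}\,dk,
\end{equation}
where the integral is over the diameter of the disk. The right side tends to $0$ with $\eta$, uniformly in $t$ and $\zeta\in K$.

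For fixed small $y$, Lemma \ref{pc} and \eqref{free} give, as $t\to\infty$,
\begin{equation}\label{Houter}
H_{22}(k_0+iy)=(\sqrt t/\ell)^{-i\nu}(iy)^{-i\nu}\,d_{(0,k_*)}(k_*+iy)+O(y)+o(1),
\end{equation}
where $k_*=k_0(\zeta_*)$ and $\nu$ is evaluated at $\zeta$. These two estimates do not use \eqref{max}. Taking $\zeta=\zeta_*$, they show that the limit $\delta(k_0)$ exists on $K$. Shrinking $K$ again, we may assume that $\delta(k_0)$ is continuous on $K$.

By Lemma \ref{blowup}, $H_{22}(k_0+i\ell/\sqrt t)\to\chi$. So \eqref{Hcont} and \eqref{Houter} give
\[
\chi=(\sqrt t/\ell)^{-i\nu}\delta(k_0)+o(1).
\]
In view of \eqref{phi}, the estimate \eqref{Dbound} therefore holds for the explicit phase $\varphi(\zeta,t)=\alpha(\zeta,t)-t\sqrt{1-\zeta^2}$. As in the proof of $(b)$, $\mathcal D(\zeta,t,\varphi(\zeta,t))\to0$ in measure.

It remains to remove the averaging. The function $\mathcal Ae^{i\varphi}$ is a fixed measurable function of $\zeta$ times $t^{-i\nu}$. By Lemma \ref{besov}, a shift of $\zeta$ by $O(t^{-1/2})$ changes $\nu\ln t$ by a quantity that tends to $0$ in measure. The same is then true of $\mathcal Ae^{i\varphi}$. Put
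\[
\mathcal R(\zeta,t)=\min\big\{1,\ |\sqrt t\sin u(\zeta t,t)+\mathcal A\sin\alpha(\zeta,t)|\big\}.
\]
For each compact interval $I\subset(0,1)$, we conclude that
\[
\frac1{2L}\int_I\int_{-L}^L\mathcal R\big(\zeta+\xi/\sqrt t,\,t\big)\,d\xi\,d\zeta\to0.
\]
The left side equals $\int_I\mathcal R\,d\zeta+O(t^{-1/2})$. This proves $(c)$ and completes the proof of Theorem \ref{thD}. \qed

\begin{thebibliography}{99}

\bibitem{AMT} M. Alexis, G. Mnatsakanyan, and C. Thiele, Quantum signal processing and nonlinear Fourier analysis, {\it Rev. Mat. Complut.} {\bf 37} (2024).

\bibitem{ACK1} D. C. Antonopoulou, A. Chatziafratis, and S. Kamvissis, Defocusing NLS on the half-line with decaying Dirichlet data: closeness to a full-line solution, arXiv:2612.43889.

\bibitem{ACK2} D. C. Antonopoulou, A. Chatziafratis, and S. Kamvissis, Near integrability and long time asymptotics for the focusing NLS non-homogeneous Robin problem, arXiv:2612.50761.

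\bibitem{AK1} D. C. Antonopoulou and S. Kamvissis, On the Dirichlet to Neumann problem for the 1-dimensional cubic NLS equation on the half-line, {\it Nonlinearity} {\bf 28} (2015).

\bibitem{AK2} D. C. Antonopoulou and S. Kamvissis, Lax pairs: integrable, less integrable and nonintegrable systems, arXiv:2603.09224.

\bibitem{BLM} D. Bilman, L. Ling, and P. D. Miller, Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy, {\it Duke Math. J.} {\bf 169} (2020).

\bibitem{B} R. P. Boas, {\it Entire Functions}, Academic Press, 1954.

\bibitem{CLL} G. Chen, J. Liu, and B. Lu, Long-time asymptotics and stability for the sine-Gordon equation, arXiv:2009.04260.

\bibitem{CVZ} P.-J. Cheng, S. Venakides, and X. Zhou, Long-time asymptotics for the pure radiation solution of the sine-Gordon equation, {\it Comm. Partial Differential Equations} {\bf 24} (1999).

\bibitem{DZ} P. Deift and X. Zhou, A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation, {\it Ann. of Math.} {\bf 137} (1993).

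\bibitem{F} A. S. Fokas, Integrable nonlinear evolution equations on the half-line, {\it Comm. Math. Phys.} {\bf 230} (2002).

\bibitem{F2} A. S. Fokas, Linearizable initial-boundary value problems for the sine-Gordon equation on the half-line, arXiv:nlin/0412010.

\bibitem{FI} A. S. Fokas and A. R. Its, An initial-boundary value problem for the sine-Gordon equation in laboratory coordinates, {\it Theoret. and Math. Phys.} {\bf 92} (1992), 964--978.

\bibitem{G} J. B. Garnett, {\it Bounded Analytic Functions}, Academic Press, 1981.

\bibitem{HL} L. Huang and J. Lenells, Construction of solutions and asymptotics for the sine-Gordon equation in the quarter plane, arXiv:1710.01530.

\bibitem{I} A. R. Its, Asymptotic behavior of the solutions to the nonlinear Schr\"odinger equation, and isomonodromic deformations of systems of linear differential equations, {\it Soviet Math. Dokl.} {\bf 24} (1981).

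\bibitem{K} S. Kotani, On limit set of KdV flow: an extension of Remling theorem, arXiv:1304.6785.

\bibitem{R} C. Remling, The absolutely continuous spectrum of Jacobi matrices, {\it Ann. of Math.} {\bf 174} (2011).

\bibitem{RW} {\it Spectral characterization of rogue waves of infinite order}, preprint, arXiv:2612.35928.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II, {\it Funct. Anal. Appl.} {\bf 13} (1979).

\end{thebibliography}

\end{document}
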